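# Hörmander's theorem and regularization by noise for Hermite processes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove two theorems on differential equations driven by Hermite processes of any order $q$ and index $H\in(1/2,1)$. First, the solution has a $C^\infty$ density wherever Hörmander's bracket condition holds. The condition at the starting point alone gives absolute continuity, but for $q\ge2$ it does not give smoothness. Second, elliptic Hermite noise restores path-by-path uniqueness for drifts of Hölder regularity $\alpha>1-1/(2H)$, the threshold known for fractional Brownian motion. Both proofs rest on one fact: on any grid, the increments of a Hermite process are conditionally independent polynomials of single Gaussian variables, with deterministic leading coefficients. This also shows that all finite-dimensional densities of Hermite processes are entire functions.

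## 1. Introduction

Fix an integer $q\ge1$ and $H\in(1/2,1)$. Let $Z=(Z^1,\dots,Z^m)$ consist of independent Hermite processes of order $q$ and index $H$. Order $1$ is fractional Brownian motion (fBm), and order $2$ is the Rosenblatt process.

Arras [1] analysed the forward integral for $q\le2$, proved an Itô formula for the Rosenblatt process, and proposed extending this calculus to every order; see also [6]. For integrands that are Hölder of order above $1/2$, the forward integral is the Young integral, and all our integrals are taken in this sense. As [1] stresses, pathwise integration alone does not reveal stochastic properties. For differential equations, two central such properties are hypoellipticity and regularization by noise. We establish both for every $q$.

### Previous results

For fBm, Hörmander's theorem is due to Baudoin and Hairer [2]; see [4, 13] for rougher and more general Gaussian noises. Uniqueness for $C^\alpha$ drifts with $\alpha>1-1/(2H)$ is due to Catellier and Gubinelli [5] for additive fBm, and to Dareiotis and Gerencsér [7] for multiplicative fBm. See [14] for the sharpness of that threshold.

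For $q\ge2$, the best results we know are these.

* Loosveldt, Nachit and Nourdin [18] proved absolute continuity of the solution for elliptic equations with $C_b^3$ coefficients.
* The finite-dimensional distributions of $Z$ itself are absolutely continuous, by Loosveldt, Nachit, Nourdin and Tudor [19]. They have Schwartz densities for every $q$, by Moldavskaya [20].
* For $q=2$, Kerchev, Nourdin, Saksman and Viitasaari [16] obtained Fourier estimates and local times by spectral methods.

We know of no previous Hörmander theorem, and no uniqueness theorem for general Hölder drifts, for any $q\ge2$.

### New results

Let $V_0,\dots,V_m$ be $C^\infty$ vector fields on $\mathbb R^d$, with no growth assumption. Let $X$ be the maximal solution of

$$dX_t=V_0(X_t)\,dt+\sum_{i=1}^mV_i(X_t)\,dZ^i_t,\qquad X_0=x_0,\tag{1}$$

and let $\zeta$ be its explosion time. Put

$$\mathcal V_0=\{V_1,\dots,V_m\},\qquad \mathcal V_{k+1}=\mathcal V_k\cup\{[V_i,U]:0\le i\le m,\ U\in\mathcal V_k\}.$$

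Let $\mathcal U$ be the open set of points at which $\bigcup_k\mathcal V_k$ spans $\mathbb R^d$.

**Theorem 1 (Hörmander's theorem).** Let $T>0$ and $\pi_T=\mathbb P(X_T\in\cdot\,,\ \zeta>T)$.

(a) The restriction of $\pi_T$ to $\mathcal U$ has a $C^\infty$ density.

(b) If $x_0\in\mathcal U$, then $\pi_T$ is absolutely continuous on $\mathbb R^d$.

(c) For $q\ge2$, the density in (b) need not be $C^\infty$ on $\mathbb R^d$, even for $C_b^\infty$ fields. For $q\ge3$ it need not be bounded.

For example, (a) gives a smooth density for a planar Hermite process together with its Lévy area. Part (c) marks a difference from fBm, where $x_0\in\mathcal U$ and $C_b^\infty$ fields give smoothness everywhere [2].

**Theorem 2 (regularization by noise).** Let $1-\frac1{2H}<\alpha<1$. Let $b:[0,T]\times\mathbb R^d\to\mathbb R^d$ be measurable with $\sup_t\|b(t,\cdot)\|_{C^\alpha}<\infty$, where the norm includes the supremum norm. Let $\sigma\in C_b^\infty(\mathbb R^d;\mathbb R^{d\times m})$ satisfy $\sigma\sigma^\top\ge c_\sigma^2\,\mathrm{Id}$ with $c_\sigma>0$. Then, almost surely, for every $x_0\in\mathbb R^d$ the equation

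$$X_t=x_0+\int_0^tb(r,X_r)\,dr+\int_0^t\sigma(X_r)\,dZ_r\tag{2}$$

has exactly one solution among all paths that are Hölder of some order above $1/2$. This solution is adapted to the filtration of $Z$.

This is path-by-path uniqueness in the sense of Davie [8]. We do not address optimality of the threshold for $q\ge2$.

**Theorem 3 (local nondeterminism).** Let $m=1$, and let $(\mathcal F_s)$ be the filtration of the underlying white noise. There is $c=c(q,H)>0$ such that, for all $n$, all $t_0<\dots<t_n$ and all $\lambda\in\mathbb R^n$,

$$\Big|\mathbb E\Big[e^{\mathrm i\sum_k\lambda_k(Z_{t_k}-Z_{t_{k-1}})}\,\Big|\,\mathcal F_{t_0}\Big]\Big|\le\exp\Big(-\sum_{k=1}^n\big\lfloor c|\lambda_k|^{1/H}(t_k-t_{k-1})\big\rfloor\Big).$$

In particular, for $0<t_1<\dots<t_n$, the density of $(Z_{t_1},\dots,Z_{t_n})$ extends to an entire function on $\mathbb C^n$.

### Method

The Gaussian proofs meet two obstacles when $q\ge2$. The variable $Z_t-\mathbb E[Z_t|\mathcal F_s]$ is neither Gaussian nor independent of the past. Also, the Jacobian of (1) can fail to have moments, since $\mathbb Ee^{p|Z_T|}=\infty$ for large $p$.

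Proposition 4 removes the first obstacle. We move the white noise in directions whose fractional integrals are disjoint bumps, so that each direction changes only one increment of $Z$. Infinitesimally, this tests the fractional gradient of [1] against compactly supported variations of the underlying Gaussian field. We avoid the second obstacle by integrating by parts in finitely many variables, on a final time window that shrinks with the Fourier frequency.

Several ideas come from elsewhere. Conditioning on all but finitely many Gaussian coordinates is the stratification method [9], and polynomial expansions under Cameron–Martin shifts are used in [18]. Short final windows appear in [10]. Lemma 7 adapts the deterministic Norris lemma of Hairer and Pillai [13]. Section 5 uses a direct form of shifted stochastic sewing [17, 12, 7], followed by a flow comparison in the spirit of Shaposhnikov [22].

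## 2. Preliminaries

We write $[z]_{\gamma,S}$ for the $\gamma$-Hölder seminorm on $S$, and $z(I)$ for the increment of $z$ over an interval $I$. The notation $O(\delta^\infty)$ means $O(\delta^N)$ for every $N$.

### Hermite processes

Put

$$a=\frac{1-H}q,\qquad \kappa=\frac12-a,\qquad k_u(x)=\frac{(u-x)_+^{\kappa-1}}{\Gamma(\kappa)}.$$

Let $W^1,\dots,W^m$ be independent white noises on $\mathbb R$, with multiple integrals $\mathcal I^i_j$. Let $\mathcal F_s$ be generated by their restrictions to $(-\infty,s]$. All $\sigma$-fields are completed. For $t\in\mathbb R$ define

$$Z^{i,0}_t=t,\qquad Z^{i,j}_t=\mathcal I^i_j\Big(\int_0^tk_u^{\otimes j}\,du\Big)\quad(1\le j\le q).$$

Up to a normalizing constant, which we ignore, $Z^{i,j}$ is the Hermite process of order $j$ and index $1-ja\ge H$. Thus $Z^i=Z^{i,q}$.

Write $\mathbf Z=(Z^{i,j})$, and let $[\mathbf Z]_{\gamma,S}$ be the maximum of the seminorms of its components. By hypercontractivity and Kolmogorov's criterion, this has all moments when $\gamma<H$ and $S$ is compact. For deterministic $C^1$ functions $\psi$, approximation by step functions gives

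$$\int_0^t\psi\,dZ^{i,j}=\mathcal I^i_j\Big(\int_0^t\psi(u)k_u^{\otimes j}\,du\Big).\tag{3}$$

An *enhanced path* is a family $\mathbf z=(z^{i,j})_{1\le i\le m,\,0\le j\le q}$ of paths vanishing at $0$, locally Hölder of every order below $H$, with $z^{i,0}_t=t$. We set $z^i=z^{i,q}$ and $z^0_t=t$.

### Young calculus

We use the following standard facts [11], for $\gamma>1/2$ and intervals $S$ of bounded length.

**(Y1)** The ordinary chain rule holds, and
$$\Big|\int_s^tf\,dz-f_s(z_t-z_s)\Big|\le C[f]_\gamma[z]_\gamma|t-s|^{2\gamma}.$$

**(Y2)** The fundamental solution of the matrix equation $dJ=(dA)J$ has norm at most $C\exp(C[A]_\gamma^{1/\gamma})$.

**(Y3)** For $C_b^\infty$ fields, the equation $dx=\sum_{i=0}^mV_i(x)\,dz^i$ on $S$ generates a flow of smooth diffeomorphisms. The terminal value is a Fréchet-smooth function of the initial value and of $z\in C^\gamma$. Its derivative in a direction $w$ is
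$$\sum_i\int_SJ_tV_i(x_t)\,dw^i_t,$$
where $J_t$ is the Jacobian of the flow from time $t$ to the end of $S$, evaluated at $x_t$. When $[z]_{\gamma,S}\le K$, the derivatives of each positive order, $[x]_\gamma$, $\|J\|_\infty$ and $[J]_\gamma$ are bounded uniformly in $z$, $S$ and the initial value.

The smoothness and the derivative bounds in (Y3) follow from the implicit function theorem in $C^\gamma$ and (Y2). Time reversal gives the same bounds for the inverse flow.

## 3. Conditionally independent increments

For $\phi\in C_c^\infty(\mathbb R)$, let

$$\partial^\kappa\phi(x)=\frac1{\Gamma(1-\kappa)}\int_{-\infty}^x(x-v)^{-\kappa}\phi'(v)\,dv$$

be its fractional derivative [21]. It is bounded and vanishes to the left of the support of $\phi$. Its Fourier transform has modulus $|\omega|^\kappa|\hat\phi(\omega)|$. The beta integral and Plancherel's theorem give

$$\int k_u(x)\,\partial^\kappa\phi(x)\,dx=\phi(u),\qquad \|\partial^\kappa\phi\|_2^2=c_\kappa\iint\frac{|\phi(u)-\phi(v)|^2}{|u-v|^{1+2\kappa}}\,du\,dv.\tag{4}$$

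Fix a nonnegative $\varphi\in C_c^\infty((0,1))$ with $\|\partial^\kappa\varphi\|_2^2=1/2$, and put $c_0=\int\varphi^q>0$. For $I=[t,t+h]$, set

$$\varphi_I(u)=\varphi\Big(\frac{u-t}h\Big),\qquad e_I=h^{-a}\,\partial^\kappa\varphi_I.$$

By scaling, $\|e_I\|_2^2=1/2$.

For $\phi\in C_c^\infty(\mathbb R;\mathbb R^m)$, define the shift of an enhanced path by

$$(\tau_\phi\mathbf z)^{i,j}_t=\sum_{l=0}^j\binom jl\int_0^t(\phi^i)^l\,dz^{i,j-l}.$$

The binomial theorem gives $\tau_\phi\tau_\psi=\tau_{\phi+\psi}$.

**Proposition 4.** Let $\mathcal P$ be a finite family of compact intervals in $[s,\infty)$ with disjoint interiors. For $y=(y_{i,I})_{i\le m,\,I\in\mathcal P}$, put $\phi_y^i=\sum_Iy_{i,I}|I|^{-a}\varphi_I$. On an extension of the probability space there are

* a $\sigma$-field $\mathcal G\supset\mathcal F_s$,
* a $\mathcal G$-measurable enhanced path $\widetilde{\mathbf Z}$, and
* a standard Gaussian vector $g=(g_{i,I})$ independent of $\mathcal G$,

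such that $\mathbf Z=\tau_{\phi_g}\widetilde{\mathbf Z}$. In particular, conditionally on $\mathcal G$:

(i) $Z^i(I)$ is a polynomial of degree $q$ in the single variable $g_{i,I}$, with leading coefficient $c_0|I|^H$.

(ii) $\int\varphi_I\,dZ^{i,q-1}$ is a polynomial of degree $q-1$ in $g_{i,I}$, with leading coefficient $c_0|I|^{H+a}$.

*Proof.* The components can be treated independently, so take $m=1$. For any $u,v$, at most two terms of
$$\phi_y(u)-\phi_y(v)=\sum_Iy_I|I|^{-a}\big(\varphi_I(u)-\varphi_I(v)\big)$$
are nonzero. Hence (4) gives
$$\Big\|\sum_Iy_Ie_I\Big\|_2^2\le2\sum_Iy_I^2\|e_I\|_2^2=|y|^2.$$
So the Gram matrix $\mathsf G$ of $(e_I)$ satisfies $\mathsf G\le\mathrm{Id}$.

Take a standard Gaussian vector $g'$ independent of $W$, and define

$$g=(W(e_I))_I+(\mathrm{Id}-\mathsf G)^{1/2}g',\qquad \widetilde W(f)=W(f)-\sum_Ig_I\langle f,e_I\rangle.$$

Then $g$ has identity covariance and $\mathbb E[W(f)g_I]=\langle f,e_I\rangle$. So $\widetilde W$ and $g$ are uncorrelated and jointly Gaussian, hence independent. Put $\mathcal G=\sigma(\widetilde W)$. Every $e_I$ vanishes on $(-\infty,s]$, so $\mathcal G\supset\mathcal F_s$.

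Define $\widetilde{\mathbf Z}=\tau_{-\phi_g}\mathbf Z$. We must show that it is $\mathcal G$-measurable. Write $e_y=\sum y_Ie_I$. For symmetric $f\in L^2(\mathbb R^j)$, let

$$Q_f(y)=\sum_{l=0}^j\binom jl\,\mathcal I_{j-l}\big(f\otimes_l(-e_y)^{\otimes l}\big),$$

where $\otimes_l$ contracts $l$ variables. This is a polynomial in $y$. Its coefficients in $L^2(\Omega)$ depend linearly and continuously on $f$.

If $f=e^{\otimes j}$ with $\|e\|_2=1$, the addition formula for the Hermite polynomials $\mathrm{He}_j$ gives
$$Q_f(g)=\mathrm{He}_j\big(W(e)-\langle e,e_g\rangle\big)=\mathrm{He}_j\big(\widetilde W(e)\big).$$
Such tensors span a dense subspace, so $Q_f(g)$ is $\mathcal G$-measurable for every $f$. For $f=\int_0^tk_u^{\otimes j}du$, formulas (3) and (4) identify $Q_f(g)$ with $\widetilde Z^{1,j}_t$.

Finally, $\phi_g=g_I|I|^{-a}\varphi_I$ on $I$. The leading coefficients in (i) and (ii) are therefore $|I|^{-qa}\int\varphi_I^q$ and $|I|^{-(q-1)a}\int\varphi_I^q$, as claimed. ∎

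The next estimates depend only on leading coefficients. The second is of van der Corput type; compare [3].

**Lemma 5.** Let $P$ be a real polynomial of degree $j\ge1$ with leading coefficient $c$, and let $g$ be standard normal. For $\varepsilon>0$ and $f\in C_b^1(\mathbb R;\mathbb C)$,

$$\mathbb P(|P(g)|\le\varepsilon)\le j(\varepsilon/|c|)^{1/j},\tag{5}$$

$$|\mathbb Ef'(P(g))|\le C_j|c|^{-1/j}\|f\|_\infty^{1/j}\|f'\|_\infty^{1-1/j}.\tag{6}$$

*Proof.* If $|P(g)|\le\varepsilon$, then $g$ lies within $(\varepsilon/|c|)^{1/j}$ of a complex root of $P$. This gives (5).

For $j=1$, (6) is Gaussian integration by parts. Let $j\ge2$. By (5), the set $\{|P'|\le\varepsilon\}$ contributes at most $C(\varepsilon/|c|)^{1/(j-1)}\|f'\|_\infty$. Its complement is a union of at most $C_j$ intervals on which $1/P'$ is monotone. On each, the Gaussian density divided by $P'$ has supremum and total variation at most $C/\varepsilon$. Writing $f'(P)=(f\circ P)'/P'$ and integrating by parts bounds this contribution by $C\|f\|_\infty/\varepsilon$. Now optimize in $\varepsilon$. ∎

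**Proof of Theorem 3.** Let $n_k=\lfloor c|\lambda_k|^{1/H}(t_k-t_{k-1})\rfloor$. Whenever $n_k\ge1$, cut $[t_{k-1},t_k]$ into $n_k$ equal pieces. Apply Proposition 4 to all these pieces, with $s=t_0$.

Increments with $n_k=0$ are $\mathcal G$-measurable. Given $\mathcal G$, the variables $\lambda_kZ(I)$ attached to the pieces are independent polynomials. Their leading coefficients have modulus at least $c_0c^{-H}$. By (6) with $f(x)=e^{\mathrm ix}$, each contributes a factor of modulus at most $e^{-1}$ if $c$ is small enough. This proves the inequality.

Since $1/H>1$, the Fourier inversion integral converges locally uniformly on $\mathbb C^n$. So the density is entire. ∎

## 4. Hörmander's theorem

In this section fix

$$\gamma\in\Big(\frac{1+H}3,H\Big),\qquad \theta\in(1+H-\gamma,\,2\gamma),\qquad \nu=2\gamma-\theta.$$

Then $\gamma>1/2$ and $\nu>0$. Fix also $\eta>0$ with $(1+\eta)(1+H-\gamma)<\theta$.

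### Roughness

For $\ell\in(0,1)$, let $\mathcal P_\ell$ consist of the intervals $[kh,(k+1)h]\subset[0,T]$ with $k\in\mathbb Z$ and $h=\ell^{1+\eta}$. Call an enhanced path *$\ell$-rough* if the following hold for every closed interval $I'\subset[0,T]$ of length $\ell$.

**(R1)** For each $1\le i\le m$, some $I\in\mathcal P_\ell$ with $I\subset I'$ satisfies $|\int\varphi_I\,dz^{i,q-1}|\ge\ell^\theta$.

**(R2)** For each $v\in\mathbb R^{m+1}$, some $I\in\mathcal P_\ell$ with $I\subset I'$ satisfies $|\sum_{i=0}^mv_iz^i(I)|\ge\ell^\theta|v|$.

**Lemma 6.** The probability that $\mathbf Z$ is not $\ell$-rough is $O(\ell^\infty)$.

*Proof.* Our choices give $h^2=o(\ell^\theta)$ and $\ell^\theta=o(h^{1+H-\gamma})$. In particular $\ell^\theta=o(h)$. Each $I'$ contains a run of $R=\lfloor\ell^{-\eta}\rfloor-1$ consecutive grid intervals, and there are at most $T/h$ such runs. Apply Proposition 4 to $\mathcal P_\ell$, and take $\ell$ small.

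*Condition (R1).* The integrals are conditionally independent polynomials with leading coefficient $c_0h^{H+a}\ge c_0h$. By (5), each has modulus below $\ell^\theta$ with conditional probability at most $1/2$. (For $q=1$ each equals $c_0h$.) So (R1) fails with probability at most $m(T/h)2^{-R}$.

*Condition (R2).* Outside an event of probability $O(\ell^\infty)$, we have $|Z(I)|\le h^\gamma$ for all $I\in\mathcal P_\ell$. Assume this bound, and let $v=(v_0,v')$ be a unit vector.

If $|v'|\le h^{1-\gamma}/4$, then $|v_0|\ge3/4$. Hence every $I$ satisfies
$$|v_0h+v'\cdot Z(I)|\ge h/2\ge\ell^\theta.$$

In the set of remaining unit vectors, take an $h^2$-net with $O(h^{-2m-2})$ points. For $v$ in the net, choose $i\ge1$ with $|v_i|\ge h^{1-\gamma}/(4\sqrt m)$. Condition on $\mathcal G$ and on the $g_{i',I}$ with $i'\ne i$. The variables $v_0h+v'\cdot Z(I)$ are then independent polynomials, with leading coefficients of modulus at least $ch^{1+H-\gamma}$. By (5), the probability that all variables in a given run have modulus at most $2\ell^\theta$ is at most $2^{-R}$.

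A union bound over runs and net points gives $O(\ell^\infty)$. Passing from a net point to a nearby unit vector changes each variable by at most $2h^2\le\ell^\theta$. ∎

### A deterministic nondegeneracy lemma

Given an integer $r\ge0$ and $\delta\in(0,1)$, define scales by

$$\ell_r=\delta,\qquad \ell_{k-1}=\ell_k^{2\gamma/\nu}.$$

Each scale is a fixed power of $\delta$, and $\ell_0\le\dots\le\ell_r$.

**Lemma 7.** Suppose the fields are $C_b^\infty$. Let $S=[s,T]\subset[0,T]$ have length at least $\delta$. Let $\mathbf z$ be $\ell_k$-rough for $0\le k\le r$, with $[\mathbf z]_{\gamma,S}\le K$. Let $x$ solve $dx=\sum_{i=0}^mV_i(x)\,dz^i$ on $S$. For a unit vector $e$, put $f_U(t)=\langle e,J_tU(x_t)\rangle$. Suppose that

$$\Big|\int f_{V_i}\varphi_I\,dz^{i,q-1}\Big|\le\ell_0^{2\gamma}\quad\text{for all }1\le i\le m\text{ and all }I\in\mathcal P_{\ell_0}\text{ with }I\subset S.\tag{7}$$

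Then $\sup_S|f_U|\le C\delta^\nu$ for all $U\in\mathcal V_r$. The constant depends only on $K$, $r$, the fields and the fixed parameters.

*Proof.* By (Y3), $[f_U]_{\gamma,S}\le C$ for $U\in\mathcal V_r$. The chain rule gives

$$df_U=\sum_{i=0}^mf_{[V_i,U]}\,dz^i.\tag{8}$$

Since $\|\varphi_I\|_\infty$ and $\|\varphi_I'\|_1$ do not depend on $I$, integration by parts gives

$$\Big[\int_0^\cdot\varphi_I\,dw\Big]_{\gamma,S}\le C[w]_{\gamma,S}.\tag{9}$$

We show by induction that $\sup_S|f_U|\le C\ell_k^\nu$ for $U\in\mathcal V_k$.

Let $k=0$ and $t\in S$. Choose $I'\subset S$ of length $\ell_0$ containing $t$, and choose $I$ by (R1). By (Y1), (9) and (7),

$$\ell_0^\theta|f_{V_i}(t)|\le\Big|\int f_{V_i}\varphi_I\,dz^{i,q-1}\Big|+C\ell_0^{2\gamma}\le C\ell_0^{2\gamma}.$$

Now let $k\ge1$, $U\in\mathcal V_{k-1}$ and $t\in S$. Put $v=(f_{[V_i,U]}(t))_{0\le i\le m}$. Choose $I'\subset S$ of length $\ell_k$ containing $t$, and choose $I$ by (R2). By (8) and (Y1),

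$$\ell_k^\theta|v|\le2\sup_S|f_U|+C\ell_k^{2\gamma}\le C\ell_{k-1}^\nu+C\ell_k^{2\gamma}\le C\ell_k^{2\gamma}.$$

Thus $|v|\le C\ell_k^\nu$, which completes the induction. ∎

### Proof of Theorem 1(a)

Fix $\chi\in C_c^\infty(\mathcal U)$. It suffices to show that the Fourier transform of $\chi\pi_T$ decays faster than every power. By compactness there are $r$ and $c_1>0$ such that

$$\max_{U\in\mathcal V_r}|\langle e,U(x)\rangle|\ge c_1\qquad(x\in\operatorname{supp}\chi,\ |e|=1).\tag{10}$$

Let $\delta$ be small and put $S=[T-\delta,T]$. All constants below are deterministic and independent of $\delta$ and of the frequency $\lambda$.

**Step 1: localization.** Let $\mathcal A_\delta$ be the set of enhanced paths that are rough at the scales $\ell_0,\dots,\ell_r$ and satisfy $[\mathbf z]_{\gamma,S}\le1$. For $\gamma<\gamma'<H$ we have $[\mathbf Z]_{\gamma,S}\le\delta^{\gamma'-\gamma}[\mathbf Z]_{\gamma',[0,T]}$. With Lemma 6, this gives
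$$\mathbb P(\mathbf Z\notin\mathcal A_\delta)=O(\delta^\infty).$$

Choose fields $\bar V_i\in C_c^\infty$ that agree with $V_i$ within distance $1$ of $\operatorname{supp}\chi$. Put $\xi=X_{T-\delta}$ if $\zeta>T-\delta$. Otherwise let $\xi$ be a fixed common zero of the $\bar V_i$ outside $\operatorname{supp}\chi$. Let $\bar X$ solve the equation with fields $\bar V_i$ on $S$, starting from $\xi$.

If $\mathbf Z\in\mathcal A_\delta$, every solution of the cut-off equation moves by at most $C\delta^\gamma<1$ on $S$. By backward uniqueness, the two equations then have the same solutions on $S$ ending in $\operatorname{supp}\chi$. Therefore

$$\int e^{\mathrm i\lambda\cdot x}\chi(x)\,\pi_T(dx)=\mathbb E\big[\chi(\bar X_T)e^{\mathrm i\lambda\cdot\bar X_T}\big]+O(\delta^\infty).\tag{11}$$

**Step 2: reduction to finite dimension.** Let $h=\ell_0^{1+\eta}$, a fixed power of $\delta$. Apply Proposition 4 to the intervals of $\mathcal P_{\ell_0}$ contained in $S$, with $s=T-\delta$. The vector $g$ has dimension $n\le m/h$, and $\xi$ is $\mathcal G$-measurable.

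Condition on $\mathcal G$. Put $\mathbf z(y)=\tau_{\phi_y}\widetilde{\mathbf Z}$. Let $F(y)$ be the terminal value of the cut-off equation on $S$, started at $\xi$ and driven by $\mathbf z(y)$. Then $F:\mathbb R^n\to\mathbb R^d$ is smooth and $\bar X_T=F(g)$. The group property of $\tau$ gives

$$\frac{\partial}{\partial y_{i,I}}z^{i,j}(y)=jh^{-a}\int_0^\cdot\varphi_I\,dz^{i,j-1}(y),\tag{12}$$

and components with a different index $i$ do not depend on $y_{i,I}$. Hence, by (Y3),

$$\frac{\partial F}{\partial y_{i,I}}(y)=qh^{-a}\int J_t\bar V_i(x_t)\varphi_I(t)\,dz^{i,q-1}_t(y).\tag{13}$$

Define
$$G_0=\{y:\mathbf z(y)\in\mathcal A_\delta,\ |y|_\infty\le1/h\},\qquad G=G_0\cap F^{-1}(\operatorname{supp}\chi).$$
Since $\mathbf z(g)=\mathbf Z$, the unconditional probability that $g\notin G_0$ is $O(\delta^\infty)$. Let $G'$ be the set of points at $\ell^\infty$-distance at most $2h^6$ from $G$.

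**Step 3: bounds on $G'$.** By (9) and (12), every partial derivative of $\mathbf z(y)$ of order $k$ has seminorm at most $(C/h)^k[\mathbf z(y)]_{\gamma,S}$. Gronwall's inequality along segments gives
$$[\mathbf z(y)]_{\gamma,S}\le e^{Cnh^5}\le2\qquad(y\in G').$$
By (Y3), the partial derivatives of $F$ of order $k\ge1$ are therefore bounded by $C_kh^{-k}$ on $G'$.

Let $e=\lambda/|\lambda|$ and $\Theta=e\cdot F$. Take $y\in G$. For small $\delta$, (10) contradicts the conclusion of Lemma 7 at $t=T$. So (7) fails. By (13), some first partial derivative of $\Theta$ at $y$ has modulus at least $\ell_0^{2\gamma}\ge h^2$.

Within distance $2h^6$ of $y$, that derivative changes by at most $Cnh^{-2}h^6\le Ch^3$. Thus

$$|\nabla\Theta|\ge h^2/2\quad\text{on }G'.\tag{14}$$

**Step 4: integration by parts.** Convolve the indicator of $\overline G+[-h^6,h^6]^n$ with a product of one-dimensional mollifiers supported in $[-h^6,h^6]$. The result $\Psi$ takes values in $[0,1]$, equals $1$ on $G$, and is supported in $G'$. Its partial derivatives of order $k$ are bounded by $C_kh^{-6k}$, independently of $n$.

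The function $(1-\Psi)\chi(F)$ vanishes on $G_0$. It therefore contributes $O(\delta^\infty)$ to (11).

Put $w=\Psi\chi(F)$, let $p_n$ be the standard Gaussian measure on $\mathbb R^n$, and define
$$\mathcal Dw=\sum_{k=1}^n(\partial_k-y_k)\Big(\frac{w\,\partial_k\Theta}{|\nabla\Theta|^2}\Big).$$
Integrating by parts $N$ times gives
$$\int e^{\mathrm i|\lambda|\Theta}w\,dp_n=\Big(\frac{\mathrm i}{|\lambda|}\Big)^N\int e^{\mathrm i|\lambda|\Theta}\,\mathcal D^Nw\,dp_n.$$

On $G'$, the quantities $n$, $|y|_\infty$ and $|\nabla\Theta|^{-1}$ are bounded by constants times powers of $1/h$. So are all derivatives of $w$ and $\nabla\Theta$. Hence $|\mathcal D^Nw|\le C_N\delta^{-A_N}$ for deterministic $C_N,A_N>0$.

Averaging over $\mathcal G$, we obtain for all $N$ and $M$
$$\Big|\int e^{\mathrm i\lambda\cdot x}\chi(x)\,\pi_T(dx)\Big|\le C_N|\lambda|^{-N}\delta^{-A_N}+C_M\delta^M.$$
For large $|\lambda|$, choose $\delta=|\lambda|^{-N/(2A_N)}$ and $M\ge A_N$. The right side is then $O(|\lambda|^{-N/2})$, and $N$ is arbitrary. ∎

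### Proof of Theorem 1(b)

On $\{\zeta>T\}$ the path stays in some ball. By cutting off outside countably many balls, we may assume that the fields are $C_b^\infty$. Choose $r$ such that $\mathcal V_r$ spans $\mathbb R^d$ at $x_0$, and take $S=[0,T]$. Since $J_0$ is invertible, the random variable
$$\Delta=\min_{|e|=1}\max_{U\in\mathcal V_r}|\langle e,J_0U(x_0)\rangle|$$
is strictly positive.

Let $E_\delta$ be the event that the vectors $\int J_tV_i(X_t)\varphi_I(t)\,dZ_t^{i,q-1}$, for $1\le i\le m$ and $I\in\mathcal P_{\ell_0}$, span $\mathbb R^d$. Suppose $E_\delta$ fails, $\mathbf Z$ is rough at the scales $\ell_0,\dots,\ell_r$, and $[\mathbf Z]_{\gamma,S}\le K$. Lemma 7, applied to a unit vector orthogonal to these vectors, gives $\Delta\le C_K\delta^\nu$. Letting $\delta\to0$ and then $K\to\infty$, Lemma 6 shows that $\mathbb P(E_\delta)\to1$.

As in Step 2, write $X_T=F(g)$ conditionally on $\mathcal G$, now using all of $\mathcal P_{\ell_0}$. By (13), $E_\delta$ is the event that $F$ is a submersion at $g$. Preimages of Lebesgue-null sets under submersions are null. So every null Borel set has $\pi_T$-measure at most $\mathbb P(E_\delta^c)$, which tends to $0$. ∎

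### Proof of Theorem 1(c)

Take $d=m=1$, $V_0=0$, $V_1=\sin$ and $x_0=\pi/2\in\mathcal U$. Then $X_T=2\arctan e^{Z_T}$. It lies in $(0,\pi)$, within distance $2e^{-|Z_T|}$ of $\{0,\pi\}$.

A nonzero element of the $q$-th Wiener chaos satisfies $\mathbb P(|Z_T|>u)\ge\exp(-Cu^{2/q})$ for large $u$ [15, Theorem 6.12].

A density that is smooth on $\mathbb R$ would vanish to infinite order at $0$ and $\pi$. This would force $\mathbb P(|Z_T|>u)\le C_Ne^{-Nu}$ for every $N$, which is impossible for $q\ge2$. A bounded density would force this bound with $N=1$, which is impossible for $q\ge3$. ∎

## 5. Regularization by noise

By scaling, take $T=1$. The hypothesis on $\alpha$ says that $\rho:=H(1-\alpha)$ lies in $(0,1/2)$. It also lets us choose a new exponent $\gamma\in(1/2,H)$ so close to $H$ that

$$\mu:=\min\{2\gamma,\,1+\alpha\gamma\}>H(2-\alpha).\tag{15}$$

Fix $\beta$ with $1/2<\beta<\min\{\gamma,1-\rho\}$. Write $Z_{u,r}=Z_r-Z_u$ and $M=[Z]_{\gamma,[-1,1]}$. Let $\mathbb E_u$ denote conditional expectation given $\mathcal F_u$, computed with a regular conditional law.

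### Conditional smoothing

**Lemma 8.** Let $-1\le u<r\le1$ and $k\in\{1,2\}$. Almost surely, for all $f\in C_b^\infty(\mathbb R^m)$,

$$|\mathbb E_u\nabla^kf(Z_{u,r})|\le C\|f\|_{C^\alpha}(r-u)^{H(\alpha-k)},$$

$$|\mathbb E_u[\nabla^kf(Z_{u,r})\otimes Z_{u,r}]|\le C\|f\|_{C^\alpha}(r-u)^{H(\alpha-k)+\gamma}\,\mathbb E_uM.$$

The constant $C$ is deterministic and independent of $u$ and $r$.

*Proof.* Cut $[u,r]$ into equal intervals $I_0,\dots,I_{3q}$ and apply Proposition 4 with $s=u$. Let $Q_pf(x)=\mathbb E[f(x+Z(I_p))\,|\,\mathcal G]$. These convolution operators are contractions in the supremum norm and do not enlarge Fourier supports.

Suppose $f$ is bounded, with Fourier support in an annulus $|\omega|\asymp2^j$. By Bernstein's inequalities, $f=\sum_i\partial_if_i$ with $\|f_i\|_\infty\le C2^{-j}\|f\|_\infty$ and $\|\partial_if_i\|_\infty\le C\|f\|_\infty$. The coordinates of $Z(I_p)$ are conditionally independent. Applying (6) to $f_i$ in the $i$-th coordinate gives
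$$\|Q_pf\|_\infty\le C\big(2^j(r-u)^H\big)^{-1/q}\|f\|_\infty.$$

Let $Q$ be a product of any $3q$ of these operators. For general $f$, the Littlewood–Paley decomposition yields

$$\|Q\nabla^kf\|_\infty\le C\|f\|_{C^\alpha}\sum_{j\ge-1}2^{j(k-\alpha)}\min\big\{1,(2^j(r-u)^H)^{-3}\big\}\le C\|f\|_{C^\alpha}(r-u)^{H(\alpha-k)}.$$

This proves the first bound conditionally on $\mathcal G$.

For the second, write the weight as $Z_{u,r}=\sum_pZ(I_p)$. In the $p$-th term, integrate out the other $3q$ increments first, and then use $|Z(I_p)|\le M(r-u)^\gamma$.

The conditional law given $\mathcal F_u$ is a mixture of the conditional laws given $\mathcal G$, so both bounds follow. ∎

The same bounds hold for $\nabla^kf(y+\Sigma Z_{u,r})$, where $f$ is defined on $\mathbb R^d$. Here $y$ and $\Sigma$ may be $\mathcal F_u$-measurable, provided $|\Sigma|\le\|\sigma\|_\infty$ and $\Sigma\Sigma^\top\ge\frac14c_\sigma^2\,\mathrm{Id}$. To see this, apply the lemma to $f(y+\Sigma\,\cdot)$ and multiply by a bounded right inverse of $\Sigma$.

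### Proof of Theorem 2

By Doob's inequality, $M^*=\sup\{\mathbb E_uM:u\in[-1,1]\text{ dyadic}\}$ is almost surely finite. Below, $K\ge1$ denotes a finite random constant determined by $M$, $M^*$ and the coefficients. It may change from line to line, but never depends on the approximation index or the starting point.

**Step 1: reduction to an ODE.** Set $b=0$ for negative times. Let $b^n$ be the spatial mollification of $b$ at scale $2^{-n}$. Let $\Lambda_t$ be the flow of $dx=\sigma(x)\,dZ$ started at time $-1$, and put

$$B(t,x)=\nabla\Lambda_t(x)^{-1}\,b(t,\Lambda_t(x)).$$

Define $B^n$ in the same way from $b^n$. By the Young chain rule, $X$ solves (2) if and only if $\psi_t=\Lambda_t^{-1}(X_t)$ solves $\dot\psi=B(t,\psi)$ with $\psi_0=\Lambda_0^{-1}(x_0)$. By (Y3),

$$\|B\|_\infty+\|B^n\|_\infty\le K,\qquad \|B-B^n\|_\infty\le K2^{-n\alpha},\qquad \|\nabla^2B^n\|_\infty\le K4^n.\tag{16}$$

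Solutions exist by Carathéodory's theorem. Let $\Phi^n_{s,t}$ be the flow of $B^n$, and set

$$L_n(x)=\sup_{0\le s\le t\le1}\big|\nabla\Phi^n_{s,t}\big(\Phi^n_{0,s}(x)\big)\big|.$$

**Step 2: the Jacobian along one trajectory.** We claim that

$$L_n(x)\le K\mathcal E_{n,x}\ \text{ a.s.},\qquad\text{where }\sup_{n,x}\mathbb E\,\mathcal E_{n,x}^p<\infty\text{ for every }p.\tag{17}$$

Fix $n$ and $x$. In this step, $X$ is the adapted solution with drift $b^n$ started from $x$ at time $-1$. Thus $X_t=\Lambda_t(\Phi^n_{0,t}(x))$ for $t\ge0$, and $[X]_{\gamma,[-1,1]}\le K$. Put

$$A_t=\int_0^t\nabla b^n(r,X_r)\,dr.$$

The Jacobian of $\Lambda_t\circ\Phi^n_{s,t}\circ\Lambda_s^{-1}$ along $X$ solves the linear equation driven by $A+\int\nabla\sigma(X)\,dZ$. So (Y2) and (Y3) give

$$L_n(x)\le K\exp\big(C[A]_\beta^{1/\beta}\big).\tag{18}$$

We split $A$ into a $K$-Lipschitz path and a path with Gaussian tails. Define the Euler approximation

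$$X^s_r=X_s+\int_s^rb^n(v,X_s)\,dv+\sigma(X_s)Z_{s,r}.$$

For $s\le u\le r$ we can write
$$X^s_r=y_0+\Sigma_0Z_{u,r},\qquad X^u_r=y_1+\Sigma_1Z_{u,r}.$$
Here $\Sigma_0=\sigma(X_s)$, $\Sigma_1=\sigma(X_u)$, and $y_0,y_1$ are $\mathcal F_u$-measurable. By (Y1) and the uniform $C^\alpha$ bound on $b^n$,

$$|y_1-y_0|\le K(r-s)^\mu,\qquad|\Sigma_1-\Sigma_0|\le K(r-s)^\gamma.\tag{19}$$

For $r\in[0,1)$ and $j\ge0$, let $r_j=2^{-j}(\lfloor2^jr\rfloor-1)$. Then $2^{-j}\le r-r_j<2^{1-j}$. Put
$$Y_j(r)=\mathbb E_{r_j}\nabla b^n(r,X_r^{r_j}).$$
Lemma 8 gives $|Y_0|\le C$. Since $\nabla b^n$ is Lipschitz in space,
$$|Y_j(r)-\nabla b^n(r,X_r)|\le K4^n2^{-j\gamma}\longrightarrow0\qquad(j\to\infty).$$
Write $Y_{j+1}-Y_j=D_j+R_j$, where

$$D_j(r)=(\mathbb E_{r_{j+1}}-\mathbb E_{r_j})\nabla b^n(r,X^{r_j}_r),$$

$$R_j(r)=\mathbb E_{r_{j+1}}\big[\nabla b^n(r,X^{r_{j+1}}_r)-\nabla b^n(r,X^{r_j}_r)\big].$$

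The bounds below hold almost surely for each $r$. By Fubini's theorem this suffices for integrating in $r$.

*The terms $R_j$.* Use (19) with $s=r_j$ and $u=r_{j+1}$. If $|\Sigma_1-\Sigma_0|\le c_\sigma/2$, the whole segment from $\Sigma_0$ to $\Sigma_1$ is uniformly elliptic. Differentiate along the segment from $(y_0,\Sigma_0)$ to $(y_1,\Sigma_1)$, and apply both bounds of Lemma 8 with $k=2$:

$$|R_j|\le C2^{jH(2-\alpha)}\big(|y_1-y_0|+|\Sigma_1-\Sigma_0|\,2^{-j\gamma}M^*\big)\le K2^{-j(\mu-H(2-\alpha))}.$$

If $|\Sigma_1-\Sigma_0|>c_\sigma/2$, bound the two terms of $R_j$ separately, using $k=1$:
$$|R_j|\le C2^{j\rho}\le C'2^{j\rho}|\Sigma_1-\Sigma_0|\le K2^{-j(\gamma-\rho)}.$$
By (15) and $\gamma>\rho$, we get $\sum_j|R_j|\le K$. Hence $N_t=\sum_j\int_0^tD_j(r)\,dr$ converges, and $A-N$ is $K$-Lipschitz.

*The terms $D_j$.* Lemma 8 gives the deterministic bound $|D_j|\le C2^{j\rho}$. On the block $[k2^{-j},(k+1)2^{-j})$ we have $r_j=(k-1)2^{-j}$ and $r_{j+1}\le k2^{-j}$. So $D_j(r)$ is $\mathcal F_{k2^{-j}}$-measurable there, and has mean zero given $\mathcal F_{(k-1)2^{-j}}$.

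The integrals of $D_j$ over the successive blocks, intersected with $[s,t]$, are therefore bounded martingale differences. The Azuma–Hoeffding inequality gives, for $p\ge2$,

$$\Big\|\int_s^tD_j(r)\,dr\Big\|_{L^p}\le C\sqrt p\;2^{j\rho}\big((t-s)\min\{2^{-j},t-s\}\big)^{1/2}.$$

Since $0<\rho<1/2$, summing over $j$ yields
$$\|N_t-N_s\|_{L^p}\le C\sqrt p\,(t-s)^{1-\rho}.$$
By Kolmogorov's criterion, $\|[N]_\beta\|_{L^p}\le C\sqrt p$. So $[N]_\beta$ has Gaussian tails, uniformly in $n$ and $x$.

Now $[A]_\beta\le K+[N]_\beta$ and $1/\beta<2$. Thus (18) proves (17) with $\mathcal E_{n,x}=\exp(C[N]_\beta^{1/\beta})$.

**Step 3: all trajectories at once.** Use (17) with large $p$ and the Borel–Cantelli lemma. Almost surely, for all large $n$,

$$L_n(x)\le L:=K2^{n\alpha/2}\qquad\text{for all }x\in2^{-4n}\mathbb Z^d\text{ with }|x|\le n+1.$$

Let $Q=K4^n$ be the bound on $\|\nabla^2B^n\|_\infty$ in (16). Take such a grid point $x$, and suppose $0<\varepsilon:=|x'-x|\le1/(4QL^2)$. Put $w_t=\Phi^n_{0,t}(x')-\Phi^n_{0,t}(x)$.

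As long as $|w|\le2L\varepsilon$, variation of constants along the trajectory of $x$ gives
$$|w_t|\le L\varepsilon+\tfrac12LQ(2L\varepsilon)^2\le\tfrac32L\varepsilon.$$
By continuity, $|w|\le2L\varepsilon$ on all of $[0,1]$. The values of $\nabla B^n$ along the two trajectories then differ by at most $2QL\varepsilon\le1/(2L)$. Variation of constants for the linearized equations gives $L_n(x')\le L+\frac12L_n(x')$, so $L_n(x')\le2L$.

Since $QL^2\le K2^{3n}$, the grid is eventually fine enough. Almost surely, for all large $n$,

$$\sup_{|x|\le n}L_n(x)\le K2^{n\alpha/2}.\tag{20}$$

**Step 4: uniqueness.** Fix an outcome for which (16) and (20) hold. Let $\psi$ be any solution of $\dot\psi=B(t,\psi)$, from any starting point.

By (16), $\psi$ and the flows $\Phi^n$ move points by at most $K$. So (20) implies that, for large $n$, all maps $\Phi^n_{s,t}$ are $K2^{n\alpha/2}$-Lipschitz on any fixed ball.

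For a partition $0=s_0<\dots<s_k=t$, write

$$\psi_t-\Phi^n_{0,t}(\psi_0)=\sum_{i=0}^{k-1}\Big(\Phi^n_{s_{i+1},t}(\psi_{s_{i+1}})-\Phi^n_{s_{i+1},t}\big(\Phi^n_{s_i,s_{i+1}}(\psi_{s_i})\big)\Big).$$

For fixed $n$ and a sufficiently fine partition, Gronwall's inequality gives
$$|\psi_{s_{i+1}}-\Phi^n_{s_i,s_{i+1}}(\psi_{s_i})|\le2\|B-B^n\|_\infty(s_{i+1}-s_i).$$
Therefore

$$\sup_{t\le1}|\psi_t-\Phi^n_{0,t}(\psi_0)|\le K2^{n\alpha/2}\,2^{-n\alpha}\longrightarrow0.$$

Every solution of (2) is thus the uniform limit of the solutions with drift $b^n$ and the same initial value. This proves uniqueness, simultaneously for all $x_0$. The approximating solutions are adapted to the filtration of $Z$, and hence so is their limit. ∎
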